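\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\FF}{\mathbb F}\newcommand{\Af}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\cF}{\mathcal F}
\newcommand{\HM}{\mathsf{HM}}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\pdeg}{pardeg}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
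\newtheorem{remark}[equation]{Remark}
\newtheorem*{remark*}{Remark}

\begin{document}
\title[Fourier-Laplace transform and stability]{Fourier-Laplace transform and the classification of variations of complex Hodge structure on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that polarizable complex Hodge modules on the affine line, without constant summand, are equivalent to polystable vector spaces with one endomorphism and two real filtrations. One filtration is the limit of Deligne's irregular Hodge filtration, and convolution becomes the tensor product. We deduce which pairs of spectra occur, and a finite formula which decides whether a variation of Hodge structure with given numerical invariants exists on a punctured line.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $M$ be the minimal extension of a polarizable variation of complex Hodge structure on a punctured affine line with coordinate $t$. Its Hodge filtration defines the Brieskorn lattice $G_0$, a free module over $\CC[z]$, $z=\partial_t^{-1}$. In \cite{Sab10}, C.~Sabbah extends Deligne's irregular Hodge filtration \cite{Del07} to the fibre of $G_0$ at $z=1$, and identifies its jumps with the spectrum at infinity. He also shows that, under rescaling, the new supersymmetric index moves from this spectrum to the spectrum at the origin. We treat two problems which these results leave open.

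\begin{enumerate}
\item
The first question raised in \cite{Sab10} concerns the Hodge properties of Deligne's filtration. Its degeneration and functoriality are now well understood (see \cite{ESY17,Sab18}, and \cite{QZ26} for recent work). A classical Hodge structure, however, is \emph{defined} by linear algebra, namely by two opposite filtrations, while an exponential Hodge structure \cite{KS11} is defined as a Hodge module on the line. One may ask:
\begin{itemize}
\item What replaces the conjugate filtration, and what replaces oppositeness?
\item Does the resulting condition characterize the objects coming from Hodge modules, and does it allow one to recover them?
\end{itemize}

We answer both questions for pure objects with complex coefficients, by working at $z=0$. The space $H=G_0/zG_0$ carries the endomorphism $U$ induced by $t$, the limit $A_\bullet$ of Deligne's filtration, and the filtration $B^\bullet$ which defines the spectrum at the origin. If $N$ is the nilpotent part of $U$, then $UA_x\subset A_{x+1}$ and $NB^x\subset B^{x+1}$. We call such a quadruple a \emph{spectral datum}.

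Our main result (Theorem \ref{th:main}) is that $M\mapsto(H,U,A,B)$ is an \emph{equivalence} from polarizable complex Hodge modules on $\Af^1$ without constant summand to polystable spectral data of degree zero, and that it turns convolution into tensor product. These data are exactly those which admit a Hermitian metric such that
\begin{equation}\tag{$*$}\label{eq:adhm}
Q_\infty-Q_0=[U,U^\dag],
\end{equation}
where $Q_\infty$ and $Q_0$ are the selfadjoint operators which split $A$ and $B$ (Proposition \ref{prop:KN}). If $U$ is scalar, \eqref{eq:adhm} is the Hodge decomposition $H=\bigoplus_xA_x\cap B^x$. In general it describes all non-constant irreducible variations on the line by matrices, in the manner of \cite{ADHM}. The statement has the same shape as ``weakly admissible implies admissible'' in $p$-adic Hodge theory \cite{CF00}. For a tame function $f$, it implies that the Jacobian module, with multiplication by $f$ and its two filtrations, determines the non-constant part of the complex monodromy (Corollary \ref{cor:tame}).

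\medskip
\item
The second problem is to find which numerical invariants occur. We prove (Theorem \ref{th:spectra}) that $\sigma_1\le\dots\le\sigma_n$ and $a_1\le\dots\le a_n$ are the spectra at infinity and at the origin of some $M$ if and only if
\[
\sigma_1+\dots+\sigma_j\le a_1+\dots+a_j\qquad(1\le j\le n),
\]
with equality when $j=n$ and when $\sigma_{j+1}-\sigma_j>1$. This describes all pairs of limits in \cite[Th.~7.1]{Sab10}.

We then treat the Hodge-theoretic form of the Deligne--Simpson problem. Given the ranks, degrees and local exponents of the Hodge bundles, we write down a finite sum which is nonzero if and only if a polarizable variation with these invariants exists. For generic exponents, this sum gives the Betti numbers of the moduli space (Theorem \ref{th:DS}). The rank, the number of punctures and the length of the Hodge filtration are arbitrary.
\end{enumerate}

\begin{remark*}[Earlier work]
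The existence problem is solved for unitary local systems in \cite{AW98,Bel01}. For rigid local systems the Hodge invariants are computed in \cite{DS13}; see \cite{BH89,Fed18} for the hypergeometric case. Wall-crossing recursions for moduli of chains and of parabolic chains are given in \cite{GHS14,Do}.

Our analytic input is Simpson's theorem \cite{Sim90}, together with the theory of Hodge modules. The construction of \S\ref{sec:bundles} is a Nahm transform for Higgs fields fixed by $\CC^*$. That algebraic Nahm transforms preserve stability, under an admissibility condition, is due to Aker and Szab\'o \cite{AS14}. A spectral datum can also be read as a homogeneous wild Higgs bundle on $\CC^*$, so a stability condition is to be expected from \cite{BB04}. The Toda case is studied in \cite{GL14,Moc14}.

Three things are not done here. Spectral data do not see a rational structure. In Theorem \ref{th:DS}, the Jordan types of the local monodromies are not prescribed. Lastly, the criterion in that theorem is an alternating sum, not a list of inequalities.
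\end{remark*}

\section{Spectral data}

\subsection{Stability}
Filtrations of finite dimensional spaces are indexed by $\RR$, exhaustive and separated. Their jumps are counted with multiplicities.

\begin{definition}
A \emph{spectral datum} is a finite dimensional vector space $H$ with an endomorphism $U$, an increasing filtration $A_\bullet$ and a decreasing filtration $B^\bullet$ such that, for all $x\in\RR$,
\[
UA_x\subset A_{x+1},\qquad B^x=\textstyle\bigoplus_c(B^x\cap H_c),\qquad NB^x\subset B^{x+1}.
\]
Here $H_c$ is the generalized eigenspace of $U$ for $c$, and $N=U-c$ on $H_c$. Morphisms commute with $U$ and preserve both filtrations.
\end{definition}

Let $\sigma_1,\dots,\sigma_n$ be the jumps of $A$ and $a_1,\dots,a_n$ those of $B$. We set
\begin{equation}\label{eq:deg}
d_H(x)=\dim A_x-\dim H/B^{>x},\qquad\deg H=\sum_ia_i-\sum_i\sigma_i=\int_\RR d_H(x)\,dx.
\end{equation}
A $U$-stable subspace $W$ and the quotient $H/W$ are spectral data for the induced filtrations, and $\deg H=\deg W+\deg H/W$. Stability, semistability and polystability refer to the slope $\mu=\deg/\dim$. Thus a datum $H\ne0$ of degree zero is stable if $\deg W<0$ for every $U$-stable $W\ne0,H$.

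A bijective morphism does not decrease the degree, and preserves it only if it is an isomorphism. The usual consequences follow. Harder--Narasimhan filtrations exist and are unique, and a semistable datum has a filtration with stable quotients of the same slope. A nonzero morphism between stable data of the same slope is an isomorphism, so their endomorphisms are scalar.

The tensor product of two data carries $U\otimes1+1\otimes U$ and the product filtrations. We write $H(\alpha)$ for $H$ with all jumps increased by $\alpha$. This shift does not affect stability.

\subsection{The matrix equation}
Given a Hermitian metric on $H$, let $p_x$ and $p'_x$ be the orthogonal projectors onto $A_x$ and $B^x$. For $R$ large, set
\[
Q_\infty=R-\int_{-R}^Rp_x\,dx,\qquad Q_0=-R+\int_{-R}^Rp'_x\,dx.
\]
These operators split $A$ and $B$, and their eigenvalues are the $\sigma_i$ and the $a_i$. The next statement is of Kempf--Ness type (compare \cite{Kin94,Kly98,Tot94}).

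\begin{proposition}\label{prop:KN}
A spectral datum is polystable of degree zero if and only if \eqref{eq:adhm} holds for some Hermitian metric.
\end{proposition}

\begin{proof}
Assume \eqref{eq:adhm}. Taking traces gives $\deg H=0$. Let $W$ be $U$-stable, with orthogonal projector $\pi$. We have $\tr(\pi p_x)\ge\dim W\cap A_x$, with equality only if $\pi$ commutes with $p_x$. The same holds for $p'_x$. Therefore
\[
-\deg W\ge\tr\pi(Q_\infty-Q_0)=\tr\pi[U,U^\dag]=\|\pi U(1-\pi)\|^2.
\]
So $\deg W\le0$, and equality forces $\pi$ to be a morphism. Hence $H$ is polystable.

For the converse we may assume $H$ stable. Fix a basis of $H$ and of each step of the filtrations. For a metric $h$, set
\[
\Psi(h)=\|U\|_h^2+\int_{-R}^R\bigl(\log\det h|_{A_x}+\log\det h|_{B^x}\bigr)dx-2R\log\det h.
\]
This function is invariant under scaling of $h$, since $\deg H=0$. It is convex along each geodesic $s\mapsto h(e^{sS}\cdot,\cdot)$, with $S$ selfadjoint, and its derivative at $s=0$ is $\tr S([U,U^\dag]+Q_0-Q_\infty)$.

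Let $s_1<\dots<s_m$ be the eigenvalues of $S$, with $m\ge2$, and let $W_i$ be the sum of the first $i$ eigenspaces. If some $W_i$ is not $U$-stable, then $\|U\|^2$ grows exponentially as $s\to\infty$. Otherwise the slope of $\Psi$ tends to $-\sum_{i<m}(s_{i+1}-s_i)\deg W_i>0$. So $\Psi$ is proper on the space of metrics modulo scalars, and \eqref{eq:adhm} holds at a minimum.
\end{proof}

\begin{remark}\label{rem:horn}
Suppose that $H$ is polystable of degree zero and $N=0$. On each stable summand, minimize $\Psi$ among the metrics for which the $H_c$ are orthogonal. The term $\|U\|^2$ is then constant, and the $W_i$ are $U$-stable. We obtain a metric for which $Q_0$ is the block diagonal part of $Q_\infty$.
\end{remark}

\subsection{The spectral datum of a connection}
Let $G_0$ be a free $\CC[z]$-module of finite rank with an action of $z^2\partial_z$, and set $G=G_0[z^{-1}]$. As in \cite[\S1]{Sab10}, we assume that $G$ is regular at infinity, needs no ramification at the origin, and has real exponents at both points.

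At infinity, $G$ has a unique increasing filtration by $\CC[z^{-1}]$-lattices $G_{\le x}$, stable by $z\partial_z$, such that $zG_{\le x}=G_{\le x+1}$ and $z\partial_z-x$ is nilpotent on $G_{\le x}/G_{<x}$.

At the origin, the completion decomposes as $G_0^\wedge=\bigoplus_cG^\wedge_{0,c}$, where $z\partial_z-c/z$ is regular on $G_{0,c}^\wedge[z^{-1}]$. Let $V^xG^\wedge$ be the sum of the Deligne lattices of these regular connections with exponents in $[x,x+1)$.

Let $U$ be induced by $z^2\partial_z$ on $H=G_0/zG_0$. Let $A_x$ and $B^x$ be the images in $H$ of $G_0\cap G_{\le x}$ and $G_0^\wedge\cap V^xG^\wedge$. This is a spectral datum, denoted by $\Phi(G_0)$. The spectral polynomials of \cite{Sab10} are $\mathrm{SP}^\infty=\prod(T+\sigma_i)$ and $\mathrm{SP}^0=\prod(T+a_i)$.

\begin{lemma}\label{lem:tensor}
We have $\Phi(G_0\otimes_{\CC[z]}G'_0)=\Phi(G_0)\otimes\Phi(G'_0)$.
\end{lemma}

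\begin{proof}
Lift a basis of $\gr^AH$ to elements $e_i\in G_0\cap G_{\le\sigma_i}$. Since $zG_0\cap G_{\le x}=z(G_0\cap G_{\le x-1})$, and this space is zero for $x\ll0$, induction shows that the $z^je_i$ with $j\ge0$ and $\sigma_i+j\le x$ form a basis of $G_0\cap G_{\le x}$. The same argument, with $z$-adic convergence, gives a basis of $G_0^\wedge$ adapted to $V^\bullet$. Both filtrations of $G\otimes G'$ are product filtrations, by their characterization in terms of exponents. So products of adapted bases are adapted.
\end{proof}

\section{A review on complex Hodge modules on the affine line}

\subsection{Hodge modules and Brieskorn lattices}\label{subsec:HM}
We refer to \cite{Sai88,Sai90}, and to \cite[\S5]{Sab10} and \cite{DS13,SS22,SS} for complex coefficients. Hodge filtrations are increasing. The weight can be changed at will for complex Hodge structures, and we ignore it.

Polarizable complex Hodge modules on the algebraic line $\Af^1$ form a semisimple category. A simple object is either a Dirac module or the minimal extension of an irreducible polarizable variation on $\Af^1\smallsetminus C$, with $C$ finite. Its endomorphisms are scalar, and its $\CC[t]\langle\partial_t\rangle$-module determines it up to a shift of $F$ \cite[Prop.~1.13]{Del87}. Let $\HM$ be the full subcategory of objects without constant summand.

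For $\beta\le0$, let $V^\beta M\subset M$ be the Kashiwara--Malgrange filtration at all points of $\Af^1$ together. It is normalized so that $(t-c)\partial_t-\beta$ is nilpotent on the part of $\gr_V^\beta M$ supported at $c$. We use the following properties of a Hodge module $M$.
\begin{enumerate}
\item[(H1)] For $\beta<0$, $\partial_t:F_k\gr_V^\beta M\to F_{k+1}\gr_V^{\beta-1}M$ is bijective.
\item[(H2)] If $M$ is the minimal extension of a variation, the Hodge bundles extend to subbundles of all Deligne lattices, at infinity too, and these subbundles give $F_\bullet V^{>-1}M$. The nilpotent operator $(t-c)\partial_t$ on $\gr^0_VM$ at $c$ shifts $F$ strictly by one, and its image is isomorphic to $\gr_V^{-1}M$ at $c$.
\item[(H3)] The Hodge spectral sequence for the de Rham complex of the minimal extension of $M$ to $\PP^1$ degenerates at $E_1$ \cite{Zuc79,Sai88,SS}.
\end{enumerate}

Let $M\in\HM$. Then $\partial_t$ is injective on $M$. We set
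\[
z=\partial_t^{-1},\qquad G=M[\partial_t^{-1}],\qquad G_0=\textstyle\bigcup_kz^kF_kM,\qquad z^2\partial_z=t.
\]
The union is increasing, and $G_0$ is the Brieskorn lattice of \cite[\S1.3]{Sab10}. We write $\Phi(M)=\Phi(G_0)$. By \cite[\S\S1.1 and 6]{Sab10}, $G_0\cap G_{\le x}$ generates a subbundle of $G_0$ whose fibre at $z=1$ is the step $F_{\mathrm{Del}}^{1-x}$ of Deligne's filtration. Its fibre at $z=0$ is $A_x$.

Let $\xi:\gr_k^FM\to\gr_{k+1}^FM$ be induced by $\partial_t$. Then
\[
H=\varinjlim_k(\gr^F_kM,\xi).
\]
The natural maps $\ev:\gr_k^FM\to H$ are $\CC[t]$-linear, where $t$ acts on $H$ by $U$.

\begin{lemma}\label{lem:local}
For $\beta\le0$, the map $\ev$ induces an isomorphism
\[
\gr_k^FM/V^\beta\gr_k^FM\simeq H/B^{\beta+k+1}.
\]
\end{lemma}

\begin{proof}
We first recall the microlocal description of $V^\bullet G^\wedge$. For $k\gg0$, the modules $V^{x-1-k}M$ form a good filtration of $M$. Its Brieskorn lattice $V^xG=\bigcup_{k\gg0}z^kV^{x-1-k}M$ is stable by $t$, and $zV^xG=V^{x+1}G$. The completion of $V^xG$ therefore splits according to the eigenvalues $c$ of $t$ modulo $z$. On the summand indexed by $c$, the operator $t-c$ maps $V^x$ into $V^{x+1}$. The relation $\partial_t(t-c)z^k=z^k(\partial_t(t-c)+k)$ shows that $\partial_t(t-c)-x$ is nilpotent on its graded piece of index $x$. So this completion is $V^xG^\wedge$.

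It follows that $B^x=\varinjlim_kV^{x-1-k}\gr^F_kM$. By (H1), the map
\[
\xi:\gr_k^FM/V^\beta\gr_k^FM\to\gr_{k+1}^FM/V^{\beta-1}\gr_{k+1}^FM
\]
is bijective for $\beta\le0$. Passing to the limit gives the lemma.
\end{proof}

Let $M*M'\in\HM$ be the additive middle convolution, with its constant summands removed. The Thom--Sebastiani formula, recalled in Appendix \ref{app}, reads
\begin{equation}\label{eq:TS}
G_0(M*M')\simeq G_0(M)\otimes_{\CC[z]}G_0(M').
\end{equation}

\subsection{Parabolic systems of Hodge bundles}
We describe a parabolic bundle $E$ on $(\PP^1,C\cup\{\infty\})$ by two families of lattices in its generic fibre. The first is the decreasing family $V^\beta E$ of sections on $\Af^1$ of order at least $\beta$ along $C$. The second is the increasing family of lattices at infinity of \emph{level} $s$, consisting of the sections of order at least $1-s$ in $1/t$.

For $0<s<1$, let $\cK_s(E)$ be the bundle on $\PP^1$ of sections of order $>s-1$ along $C$ and of level $s$ at infinity. The parabolic degree is
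\begin{equation}\label{eq:pdeg}
\pdeg E=\int_0^1\chi(\cK_s(E))\,ds.
\end{equation}
Indeed, both sides are additive, and for a line bundle of degree $d$ with weights in $[0,1)$ both equal $d$ plus the sum of the weights.

A \emph{parabolic system of Hodge bundles} is a finite sum $\bigoplus_kE_k$ of parabolic bundles, with maps $\xi:E_k\to E_{k+1}$ away from $C\cup\{\infty\}$ such that $\xi\,dt$ is logarithmic with respect to all the lattices. Stability is tested on graded $\xi$-stable subbundles with their induced lattices. A polarizable variation defines such a system: one takes $\gr^F$ of its Deligne lattices.

\begin{theorem}[Simpson \cite{Sim90}]\label{th:simpson}
This construction is a bijection from isomorphism classes of irreducible polarizable variations of complex Hodge structure on $\Af^1\smallsetminus C$ to isomorphism classes of stable parabolic systems of Hodge bundles of parabolic degree zero.
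\end{theorem}

In \cite{Sim90} the lattices are defined by the growth of the Hodge norm. They contain the ones above, by the norm estimates (see \cite{SS22}). The two structures coincide, since both have parabolic degree zero.

\section{From spectral data to Hodge bundles}\label{sec:bundles}

\subsection{The construction}
A spectral datum is \emph{non-resonant} if $B$ has no integral jump and $UA_k\subset A_{<k+1}$ for all $k\in\ZZ$. This property passes to subobjects and quotients. Let $H$ be non-resonant, and let $C$ be a finite set containing the eigenvalues of $U$. For $k\in\ZZ$, set
\begin{equation}\label{eq:monad}
\cF_k=\coker\bigl(t-U:A_k\otimes\cO_{\PP^1}(-1)\to A_{<k+1}\otimes\cO_{\PP^1}\bigr),\qquad E_k=\Gamma(\Af^1,\cF_k).
\end{equation}
The map $t-U$ is injective, even on the fibre at infinity. So $\cF_k$ is locally free near infinity, with fibre $A_{<k+1}/A_k$, and $H\mapsto\cF_k$ is exact on sequences $0\to W\to H\to H/W\to0$.

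For $x\in[k,k+1)$, let $\cE_x\subset\cF_k$ consist of the sections whose value at infinity lies in $A_x/A_k$. From \eqref{eq:monad} we get
\begin{equation}\label{eq:cohom}
H^0(\cE_x)=A_x,\qquad H^1(\cE_x)=0.
\end{equation}
For small $\varepsilon>0$ we have $\cE_{k+\varepsilon}=\cF_k(-\infty)$ and $\cE_{k+1-\varepsilon}=\cF_k$.

The inclusions between the steps of $A$ induce maps $\xi:E_k\to E_{k+1}$. Substituting $U$ for $t$ gives maps $\ev:E_k\to H$, with $\ev\circ\xi=\ev$. They are bijective for $k\gg0$. We set
\[
V^\beta E_k=\ev^{-1}(B^{\beta+k+1})\qquad(\beta\le0).
\]
We call $H$ \emph{admissible} if it is non-resonant and if, for all $k$,
\begin{enumerate}
\item[(a)] $\ev:E_k\to H/B^{k+1}$ is onto;
\item[(b)] $V^{>-1}E_k$ has no torsion.
\end{enumerate}

\begin{lemma}\label{lem:adm}
A non-resonant semistable datum of degree zero is admissible.
\end{lemma}

\begin{proof}
The cokernel in (a) is a quotient of $H$ on which all jumps of $A$ are $\ge k+1$ and all jumps of $B$ are $<k+1$. If it were nonzero, it would have negative degree.

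For (b), let $e\in V^{>-1}E_k$ be killed by $t-c$. Represent it by $v\in A_{<k+1}[t]$, so that $(t-c)v=(t-U)u$ with $u\in A_k[t]$. Write $u=u_0+(t-c)u_1$ with $u_0\in A_k$. Then $Uu_0=cu_0$ and $v=u_0+(t-U)u_1$. So $e$ is the class of $u_0$, and $u_0=\ev(e)\in B^{>k}$. If $u_0$ were nonzero, it would span a $U$-stable line of positive degree.
\end{proof}

Let $H$ be admissible, and set $p(t)=\prod_{c\in C}(t-c)$. We have $p(U)B^x\subset B^{x+1}$. Hence $pV^{>-1}E_k\subset V^0E_k$, and $p\xi V^\beta E_k\subset V^\beta E_{k+1}$. The lattices $V^\beta E_k$, $\beta\in(-1,0]$, extended by the rule $V^{\beta+1}=pV^\beta$, thus define a parabolic structure along $C$ for which $\xi\,dt$ is logarithmic.

At infinity we give $\cE_{k+s}$ the level $s$. For $v\in A_{<k+1}$, the section $t\xi(v)$ is the class of $Uv$. So $t\xi$ maps $\cE_x$ to $\cE_{x+1}$ near infinity. We have obtained a parabolic system of Hodge bundles $E(H)$. It has no integral weight at infinity. Since $B^{k+1}=B^{>k+1}$, it also satisfies
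\begin{equation}\label{eq:res0}
\xi V^0E_k\subset V^{>-1}E_{k+1}.
\end{equation}

\begin{lemma}\label{lem:recover}
An admissible datum $H$ is determined up to isomorphism by $E(H)$. In particular, $E(H)\ne0$ if $H\ne0$.
\end{lemma}

\begin{proof}
By (a), $\xi$ induces an isomorphism $E_{k-1}/V^0E_{k-1}\simeq E_k/V^{>-1}E_k$, both sides being $H/B^k$. So $E_k$ is the push-out of
\[
E_{k-1}\longleftarrow V^0E_{k-1}\xrightarrow{\ \xi\ }V^{>-1}E_k,
\]
and $V^\beta E_k=\xi V^{\beta+1}E_{k-1}+V^{>-1}E_k$ for $\beta\le-1$. By (b), the right-hand arrow is part of $E(H)$. By induction from $k\ll0$, $E(H)$ determines the modules $E_k$ with $\xi$ and $V^\bullet$, hence also the sheaves $\cE_x$. For $k\gg0$ we recover $(H,U,B)$ from $(E_k,t,V)$. Then \eqref{eq:cohom} gives $A$.
\end{proof}

\subsection{Comparison of stability conditions}

\begin{proposition}\label{prop:stab}
Let $H\ne0$ be admissible. Then $\pdeg E(H)=\deg H$. If this number is zero, $H$ is stable if and only if $E(H)$ is stable.
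\end{proposition}

\begin{proof}
We regard $U$-stable subquotients of $H$ as sheaves supported on $C$. For a $U$-stable $W\subset H$ and $x\notin\ZZ$, set
\[
\cK_x(W)=\ker\bigl(\ev:\cE_x(W)\to W/B^{>x}W\bigr).
\]
By \eqref{eq:cohom}, $\chi(\cK_x(W))\ge d_W(x)$. Equality holds for $W=H$, by (a). Moreover, $\cK_{k+s}(H)$ is the bundle $\cK_s$ of the $k$-th component of $E(H)$. So \eqref{eq:deg} and \eqref{eq:pdeg} give the first assertion. For a graded subbundle $S$ of $E(H)$, \eqref{eq:pdeg} reads
\[
\pdeg S=\int_\RR\chi(\cK_x(H)\cap S)\,dx.
\]
From now on, $\deg H=0$.

\smallskip
\emph{Assume that $E(H)$ is stable.} Let $W\ne0,H$ be $U$-stable, and let $S$ be the graded $\xi$-stable subbundle with the same generic fibre as $\bigoplus E_k(W)$. Then $\cK_x(W)$ has finite colength in $\cK_x(H)\cap S$. Hence $\deg W\le\pdeg S\le0$, and $H$ is semistable.

Suppose that $\deg W=0$. Then $W$ and $H/W$ are semistable of degree zero. By Lemmas \ref{lem:adm} and \ref{lem:recover}, $E(W)$ and $E(H/W)$ are nonzero. So $S\ne0,E(H)$ and $\pdeg S<0$, a contradiction.

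\smallskip
\emph{Assume that $H$ is stable.} Let $S=\bigoplus S_k$ be a graded $\xi$-stable subbundle. Consider the $U$-stable subspace
\[
W=\sum_j\ev(S_j\cap V^{>-1}E_j).
\]
For $x\in(k,k+1)$, let $\cS_x\subset\cE_x$ consist of the sections whose generic value lies in $S_k$ and whose image by $\ev$ lies in $W$. We claim that
\[
0\to\cK_x(H)\cap S\to\cS_x\xrightarrow{\ \ev\ }W/B^{>x}W\to0
\]
is exact. Exactness on the left and in the middle follows from the definition of $W$, because $\cK_x(H)\subset V^{>-1}E_k$ on $\Af^1$. For surjectivity, let $e\in S_j\cap V^{>-1}E_j$. If $j>k$, then $\ev(e)\in B^{>j}\subset B^{>x}$. If $j\le k$, then $\xi^{k-j}e$ is a section of $\cS_x$ on $\Af^1$ with image $\ev(e)$. This proves the claim.

On $H^0(\cE_x)=A_x$, the map $\ev$ is the inclusion into $H$. Hence
\begin{equation}\label{eq:ineq}
\chi(\cS_x)\le\dim H^0(\cS_x)\le\dim A_x\cap W.
\end{equation}
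It follows that $\chi(\cK_x(H)\cap S)\le d_W(x)$, and so $\pdeg S\le\deg W\le0$.

Suppose that $\pdeg S=0$. Then $W$ is $0$ or $H$, and \eqref{eq:ineq} consists of equalities for almost all $x$. If $W=H$, then $\cS_{k+1-\varepsilon}$ contains all global sections of $\cF_k$, so $S=E(H)$. If $W=0$, then $\rk S_k=\chi(\cS_{k+1-\varepsilon})-\chi(\cS_{k+\varepsilon})=0$ for all $k$, so $S=0$.
\end{proof}

\section{The classification}

\begin{theorem}\label{th:main}
The functor $\Phi$ is an equivalence from $\HM$ to the category of polystable spectral data of degree zero. There is a functorial isomorphism $\Phi(M*M')\simeq\Phi(M)\otimes\Phi(M')$.
\end{theorem}

\begin{corollary}\label{cor:tame}
Let $f$ be a cohomologically tame function on a smooth affine variety of dimension $m$. Equip $H=\Omega^m/df\wedge\Omega^{m-1}$ with multiplication by $f$ and with the two filtrations induced from the Brieskorn lattice.
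\begin{enumerate}
\item This datum is polystable of degree zero. Its stable summands correspond to the non-constant simple constituents of the Gauss--Manin system of $f$ in middle degree, and determine them.
\item If all critical points of $f$ are quasi-homogeneous, there is a Hermitian matrix whose eigenvalues form the spectrum of $f$ at infinity, and whose diagonal blocks have for eigenvalues the spectra at the various critical values.
\end{enumerate}
\end{corollary}

\begin{proof}
The Brieskorn lattice of $f$ is that of an object of $\HM$ (see \cite[\S4]{Sab08} and \cite[\S7]{Sab10}). Inverting $\partial_t$ is exact and kills only the constant constituents. So (1) follows from the theorem. In (2) we have $N=0$, and Remark \ref{rem:horn} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The last assertion follows from \eqref{eq:TS} and Lemma \ref{lem:tensor}. Both categories are semisimple, their simple objects have scalar endomorphisms, and $\Phi$ is $\CC$-linear. It therefore suffices to show that $\Phi$ induces a bijection from classes of simple objects of $\HM$ to classes of stable data of degree zero.

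Call a simple $M$ \emph{non-resonant} if $\gr_V^{-1}M=0$ and if $1$ is not an eigenvalue of its monodromy at infinity. Such an $M$ is the minimal extension of a non-constant variation on some $\Af^1\smallsetminus C$. The first three steps concern this case.

\subsubsection*{Step 1: the filtration $A$}
Let $M$ be non-resonant. For $s\in[0,1]$, extend $M$ to a sheaf $\cM_s$ on $\PP^1$ by the Deligne lattice of level $s$. Extend $F$ by (H2), and set $M_s=H^0(\cM_s)\subset M$. We have $\cM_{1-\varepsilon}=\cM_1=\cM_0(\infty)$. We claim that, for $k\in\ZZ$ and $s\in[0,1)$,
\begin{equation}\label{eq:step1}
H^1(\gr_k^F\cM_s)=0,\qquad\ev:H^0(\gr_k^F\cM_s)\xrightarrow{\ \sim\ }A_{k+s}.
\end{equation}
This is close to the computation of Deligne's filtration in \cite[\S6]{Sab10}. We give a direct argument.

By (H1) at infinity, where there is no integral exponent, the filtered de Rham complex in (H3) is quasi-isomorphic to $\partial_t:(\cM_1,F_\bullet)\to(\cM_0,F_{\bullet+1})$. The local system is irreducible and non-constant, so the hypercohomology vanishes in degrees $0$ and $2$. By (H3), the same holds for the graded complexes. That is,
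\begin{enumerate}
\item[(i)] $\xi:H^0(\gr^F_k\cM_1)\to H^0(\gr^F_{k+1}\cM_0)$ is injective;
\item[(ii)] $\xi:H^1(\gr^F_k\cM_1)\to H^1(\gr^F_{k+1}\cM_0)$ is onto.
\end{enumerate}
The map $H^1(\gr^F_k\cM_0)\to H^1(\gr^F_k\cM_s)$ is onto for $s\in[0,1]$. So (ii) gives the vanishing in \eqref{eq:step1}, by induction from $k\ll0$. Consequently $H^0(\gr^F_k\cM_s)=F_kM_s/F_{k-1}M_s$.

Next we check that $G_{\le k+s}=z^kM_s$ for $s\in[0,1)$. The right-hand side is an increasing filtration because $\partial_tM_1\subset M_0$. It is exhaustive because $\partial_t$ lowers the level by one. For $k\gg0$, the sheaf $\gr_k^F\cM_s$ is supported on $C$ and $\xi$ maps it onto $\gr_{k+1}^F\cM_s$. So $M_s$ is finitely generated over $\CC[\partial_t]$. The operator $z\partial_z=\partial_tt$ preserves $M_s$. For $0<s<1$, $\partial_tt-s$ is nilpotent on $M_s/M_{<s}$. For $s=0$, the graded piece $M_0/\partial_tM_1$ is killed by $\partial_tt$. The equality now follows by uniqueness.

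Finally, let $m\in M_1$. Then $z^km\in G_0$ means that $\partial_t^jm\in F_{k+j}M$ for some $j\ge0$. By (i), applied $j$ times, this is equivalent to $m\in F_kM$. Hence
\[
G_0\cap G_{\le k+s}=z^kF_kM_s,\qquad zG_0\cap G_{\le k+s}=z^kF_{k-1}M_s,
\]
and \eqref{eq:step1} is proved.

\subsubsection*{Step 2: the Hodge bundles}
Keep $M$ non-resonant, and set $H=\Phi(M)$ and $\cF=\gr_k^F\cM_1$. By \eqref{eq:step1},
\[
H^0(\cF)=A_{<k+1},\qquad H^0(\cF(-\infty))=A_k,\qquad H^1(\cF(-\infty))=0.
\]
Multiplication by $t$ maps the second space to the first, so $UA_k\subset A_{<k+1}$. By Lemma \ref{lem:local}, $\gr_B^kH\simeq\gr_V^{-1}\gr_k^FM=0$. Thus $H$ is non-resonant.

Since $H^1(\cF(-1))=0$, the sheaf $\cF$ has Beilinson's resolution \cite{Bei78}
\[
0\to H^0(\cF(-1))\otimes\cO(-1)\to H^0(\cF)\otimes\cO\to\cF\to0,
\]
and this is \eqref{eq:monad}. So $\cF=\cF_k$, compatibly with $\ev$. The maps $\xi$ agree as well, since they commute with $\ev$, which is injective on global sections. By \eqref{eq:step1}, $\gr_k^F\cM_s=\cE_{k+s}$.

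Lemma \ref{lem:local} shows that the two filtrations $V^\bullet$ agree and that (a) holds. Property (b) follows from (H2). Hence $H$ is admissible, and \emph{$E(H)$ is the parabolic system of Hodge bundles of $M$}. By Theorem \ref{th:simpson} and Proposition \ref{prop:stab}, $H$ is stable of degree zero and determines $M$.

\subsubsection*{Step 3: existence}
Let $H$ be non-resonant and stable of degree zero. By Lemma \ref{lem:adm}, Proposition \ref{prop:stab} and Theorem \ref{th:simpson}, $E(H)$ comes from an irreducible polarizable variation. Let $M$ be its minimal extension.

There is no integral weight at infinity, so $1$ is not an eigenvalue of the monodromy there. By \eqref{eq:res0}, the operator $(t-c)\partial_t$ on $\gr_V^0M$ induces zero on $\gr^F$. By the strictness in (H2) it is zero, and so $\gr_V^{-1}M=0$. Thus $M$ is non-resonant. Step 2 gives $E(\Phi(M))\simeq E(H)$, and Lemma \ref{lem:recover} gives $\Phi(M)\simeq H$.

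We have shown that $\Phi$ is a bijection from non-resonant simple modules to non-resonant stable data of degree zero.

\subsubsection*{Step 4: the general case}
The Fourier transform of an object $M$ of $\HM$ is the minimal extension of $G$ across $\partial_t=0$. So $M$ is simple if and only if $G$ is irreducible. In that case $G$ determines $M$ up to a shift of $F$, and $G_0$ determines $M$.

For $\alpha\notin\ZZ$, let $K_\alpha\in\HM$ be the Kummer module generated by $t^{\alpha-1}$, with the filtration for which $G_0(K_\alpha)=z^\alpha\CC[z]$. By \eqref{eq:TS}, $G_0(M*K_\alpha)=z^\alpha G_0(M)$. Hence $M\mapsto M*K_\alpha$ permutes the classes of simple objects, with inverse $M\mapsto M*K_{-\alpha}$, and $\Phi(M*K_\alpha)=\Phi(M)(\alpha)$.

If $M$ is simple and $\Phi(M)$ has no integral jump, then $M$ is non-resonant. At finite distance this follows from Lemma \ref{lem:local}. At infinity it follows from the stationary phase formula (see \cite[\S1]{DS13}): the unipotent nearby cycles of $M$ at infinity are the unipotent vanishing cycles of its Fourier transform at $\partial_t=0$, and these embed in $G_{\le0}/G_{<0}=0$.

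Given finitely many simple modules or stable data, we can choose $\alpha$ so that all their shifted jumps are non-integral. Stability of $\Phi(M)$, injectivity and surjectivity therefore all follow from the non-resonant case.
\end{proof}

\section{Variations with prescribed invariants}

\subsection{The two spectra}

\begin{theorem}\label{th:spectra}
Let $\sigma_1\le\dots\le\sigma_n$ and $a_1\le\dots\le a_n$ be real numbers, and set $\Delta_j=\sum_{i\le j}(a_i-\sigma_i)$.
\begin{enumerate}
\item They are the spectra at infinity and at the origin of an object of $\HM$ if and only if all $\Delta_j\ge0$, $\Delta_n=0$, and $\Delta_j=0$ whenever $\sigma_{j+1}-\sigma_j>1$.
\item They are the spectra of a simple object if and only if $\Delta_n=0$ and, for all $j<n$, $\Delta_j>0$ and $\sigma_{j+1}-\sigma_j\le1$.
\end{enumerate}
In both cases the singular points can be taken to be any $n$ distinct points $c_i$, with exponent $a_i$ at $c_i$.
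\end{theorem}

\begin{proof}
Let $H$ be semistable of degree zero with these jumps, so that $\Delta_n=0$. Refining $B$ to a complete $U$-stable flag gives, for each $j$, a subobject $W$ on which $B$ has the jumps $a_{j+1},\dots,a_n$. The jumps of $A$ on $W$ have sum at most $\sigma_{j+1}+\dots+\sigma_n$. So $-\Delta_j\le\deg W\le0$, and $\Delta_j>0$ for $j<n$ if $H$ is stable.

If $\sigma_{j+1}-\sigma_j>1$, then $A_{\sigma_j}$ is $U$-stable and has degree at least $\Delta_j$. So $\Delta_j=0$ and $H$ is not stable.

For the converse, taking direct sums, we may assume that $\sigma_{j+1}-\sigma_j\le1$ for all $j$. Let $H=\CC[t]/\prod(t-c_i)$ and $U=t$. Let $B$ have the jump $a_i$ on $H_{c_i}$, and let $A_x$ be spanned by the $t^{j-1}$ with $\sigma_j\le x$. This is a spectral datum of degree zero.

A $U$-stable subspace $W$ of codimension $j$ consists of the multiples of a polynomial of degree $j$. So $A$ has the jumps $\sigma_{j+1},\dots,\sigma_n$ on $W$, and $\deg W\le-\Delta_j$. Hence $H$ is semistable, and it is stable in case (2). We apply Theorem \ref{th:main} to the sum of its Jordan--H\"older factors.
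\end{proof}

\subsection{Ranks, degrees and local exponents}
Let $C$ have $\nu\ge1$ elements. After a twist by a unitary local system of rank one, we may assume that no local monodromy, at $C$ or at infinity, has the eigenvalue $1$. Consider the Deligne extension to $\PP^1$ with exponents in $(0,1)$. The \emph{invariants} of a variation are the ranks $r_k$ and the degrees $d_k$ of the bundles $\gr_k^F$, together with their parabolic weights $\alpha_{k,c,i}\in(0,1)$, for $c\in C\cup\{\infty\}$ and $1\le i\le r_k$. These weights encode the Hodge numbers of the nearby cycles. The residue formula gives
\begin{equation}\label{eq:residue}
\sum_kd_k+\sum_{k,c,i}\alpha_{k,c,i}=0.
\end{equation}

A \emph{type} $\tau=(\boldsymbol\sigma,(\mathbf a_c)_{c\in C})$ is a family of finite multisets of real numbers with $|\boldsymbol\sigma|=\sum_c|\mathbf a_c|$, and with no integer in any $\mathbf a_c$. Types are added by taking unions, and their degree is given by \eqref{eq:deg}. Given numbers $r_k,d_k,\alpha_{k,c,i}$, set
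\[
m_k=d_k-d_{k-1}+\nu r_k-r_{k-1}.
\]
If all $m_k\ge0$, we attach to these numbers the type
\begin{equation}\label{eq:type}
\mathbf a_c=\{k+\alpha_{k,c,i}\}_{k,i},\qquad\boldsymbol\sigma=\{k+1-\alpha_{k,\infty,i}\}_{k,i}\cup\{k\text{ repeated $m_k$ times}\}_k.
\end{equation}
Its degree is the left-hand side of \eqref{eq:residue}.

Write $\sigma'\lhd\sigma$ if $\sigma'<\sigma+1$, or if $\sigma'=\sigma+1\notin\ZZ$. For two types $\tau,\tau'$, set
\begin{multline*}
\chi(\tau,\tau')=\sum_c\#\{(a,a')\in\mathbf a_c\times\mathbf a'_c\mid a\le a'<a+1\}\\
-\#\{(\sigma,\sigma')\in\boldsymbol\sigma\times\boldsymbol\sigma'\mid\sigma<\sigma',\ \sigma'\lhd\sigma\}.
\end{multline*}
Fix a total order on $C$. Order the triples $p=(c,a,\sigma)$ lexicographically, with $c$ increasing, then $a$ decreasing, then $\sigma$ increasing. For $p<p'=(c',a',\sigma')$, set
\[
e(p,p')=\bigl[\sigma\lhd\sigma'\text{ and }(c\ne c'\text{ or }a\ge a'+1)\bigr]-\bigl[\sigma\le\sigma'\bigr],
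\]
where a bracket is $1$ if the condition holds and $0$ otherwise. A \emph{matching} of $\tau$ is a multiset of triples, with multiplicities $w_p$, whose projections are $\boldsymbol\sigma$ and the $\mathbf a_c$. With $g_w=\prod_{i=0}^{w-1}(q^w-q^i)$, define rational functions of $q$ by
\begin{align}
T_\tau&=\sum_{\text{matchings }w}q^{\sum_{p<p'}w_pw_{p'}e(p,p')}\prod_pg_{w_p}^{-1},\label{eq:T}\\
P_\tau&=\sum_{\tau=\tau_1+\dots+\tau_l}(-1)^{l-1}q^{-\sum_{i<j}\chi(\tau_j,\tau_i)}\,T_{\tau_1}\cdots T_{\tau_l}.\label{eq:P}
\end{align}
In \eqref{eq:P}, $\deg\tau=0$, and the sum is over ordered decompositions into nonempty types such that $\deg(\tau_1+\dots+\tau_j)>0$ for all $j<l$. Both sums are finite.

\begin{theorem}\label{th:DS}
Let $r_k,d_k,\alpha_{k,c,i}$ satisfy \eqref{eq:residue}, with $0<\sum r_k<\infty$ and $d_k=0$ when $r_k=0$.
\begin{enumerate}
\item A polarizable variation of complex Hodge structure on $\Af^1\smallsetminus C$ with these invariants exists if and only if all $m_k\ge0$ and $P_\tau\ne0$, where $\tau$ is the type \eqref{eq:type}.
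\item Suppose that these conditions hold and that no proper nonempty subtype of $\tau$ has degree zero. Then all such variations are irreducible. Their isomorphism classes are the points of a smooth projective variety of dimension $1-\chi(\tau,\tau)$, without odd cohomology, and $\sum_ib_{2i}q^i=(q-1)P_\tau$.
\end{enumerate}
\end{theorem}

We prove this by counting over finite fields, as Reineke does for quivers \cite{Rei03}. Spectral data of type $\tau$ make sense over any field containing $\nu$ given distinct elements, which we still call $C$. Over $\FF_q$, the \emph{mass} of a family of objects is $\sum1/|\mathrm{Aut}|$, summed over isomorphism classes. All data below are non-resonant. In a basis adapted to $A$, the condition on $U$ is that its component from the jump $\sigma$ to the jump $\sigma'$ vanishes unless $\sigma'\lhd\sigma$.

\begin{lemma}\label{lem:total}
The mass of all data of type $\tau$ over $\FF_q$ is $T_\tau(q)$.
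\end{lemma}

\begin{proof}
Replace $B$ by the filtration $\widetilde B_{c,a}=\bigoplus_{c'<c}H_{c'}\oplus B^aH_c$. Then $U$ preserves the coarser filtration indexed by $c$, and acts on its $c$-th quotient as $c+N$, where $N$ raises the index $a$ by at least one. Conversely, given $\widetilde B$ and such a $U$, the space $H_c$ maps isomorphically onto this quotient, and we recover $B$.

The two filtrations $A$ and $\widetilde B$ have a common splitting $H=\bigoplus_p\FF_q^{w_p}$. So the triples $(H,A,\widetilde B)$ are classified by matchings.

For a given matching, the possible $U$ form an affine space through the diagonal matrix with entries $c$. The free blocks go from $p'$ to $p$, where $p<p'$ and the first bracket in $e(p,p')$ equals $1$. An automorphism of $(H,A,\widetilde B)$ has invertible diagonal blocks, and free blocks from $p'$ to $p$, where $p<p'$ and the second bracket equals $1$. This gives \eqref{eq:T}.
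\end{proof}

The next lemma is the counterpart of the vanishing of $\mathbb H^2$ for holomorphic chains \cite{AGS06}.

\begin{lemma}\label{lem:ext}
Let $S$ and $Q$ be data of types $\tau_S$ and $\tau_Q$. Assume that, for some $\mu_0$, all quotients of $S$ have slope $\ge\mu_0$ and all subobjects of $Q$ have slope $\le\mu_0$. Then the map $\delta$ defined below is onto. Over $\FF_q$, the mass of the extensions $0\to S\to H\to Q\to0$ is $q^{-\chi(\tau_Q,\tau_S)}$.
\end{lemma}

\begin{proof}
Let $L=\Hom(Q,S)$ and $L_0=\bigoplus_c\Hom(Q_c,S_c)$ be the spaces of linear maps, with their natural filtrations. Let $\mathfrak h\subset L$ consist of the maps sending $A_x$ to $A_{x+1}$ for all $x$, and $A_k$ to $A_{<k+1}$ for all $k\in\ZZ$.

Split an extension compatibly with the $H_c$ and with $B$. Then $U$ is given by its off-diagonal block $u\in B^1L_0$, and $A$ is given by an element $\varphi\in L/A_0L$. The remaining condition is that $(u,\varphi)$ lies in the kernel of
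\[
\delta:B^1L_0\oplus L/A_0L\to L/\mathfrak h,\qquad\delta(u,\varphi)=u+U_S\varphi-\varphi U_Q.
\]
The splittings form a torsor under $B^0L_0$, so the mass is $|\ker\delta|/|B^0L_0|$. As
\[
\chi(\tau_Q,\tau_S)=\dim B^0L_0/B^1L_0-\dim\mathfrak h/A_0L,
\]
it remains to prove that $\delta$ is onto.

By the trace pairing, a linear form on $\coker\delta$ is a map $\psi:S\to Q$ which commutes with $U$ and is orthogonal to $\mathfrak h$ and to $B^1L_0$. It thus preserves generalized eigenspaces, and
\[
\psi A_x\subset A_{x-1},\qquad\psi B^x\subset B^{>x-1}.
\]
If $\psi\ne0$, these inclusions show that its image has strictly larger slope as a subobject of $Q$ than as a quotient of $S$. This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:DS}]
Let $H$ be admissible. The $k$-th component of $E(H)$, with weights in $[0,1)$, is the bundle $\ker(\cF_k\to H/B^{k+1})$. Its degree is $\dim A_k-\dim H/B^{k+1}$. Its weights at infinity are the numbers $k+1-\sigma$ with $\sigma\in(k,k+1)$, and its nonzero weights at $c$ are the numbers $a-k$ with $a\in\mathbf a_c\cap(k,k+1)$. Hence $E(H)$ has the given invariants if and only if all $m_k\ge0$ and $H$ has type \eqref{eq:type}.

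By Steps 2 and 3 of the proof of Theorem \ref{th:main}, the variations in question correspond to the polystable non-resonant data of type $\tau$. Taking Jordan--H\"older factors, one exists if and only if a semistable datum of type $\tau$ exists.

For any type $\tau'$, let $P'_{\tau'}$ be the mass of the semistable data of that type over $\FF_q$. Lemma \ref{lem:ext} applies to each step of a Harder--Narasimhan filtration. With Lemma \ref{lem:total}, it gives
\[
T_{\tau'}=\sum_{\substack{\tau'=\tau_1+\dots+\tau_l\\\mu(\tau_1)>\dots>\mu(\tau_l)}}q^{-\sum_{i<j}\chi(\tau_j,\tau_i)}P'_{\tau_1}\cdots P'_{\tau_l}.
\]
This recursion is inverted in \cite[Th.~5.1]{Rei03}, by an argument which uses only the additivity of degree and dimension and the biadditivity of $\chi$. The result is $P'_\tau=P_\tau(q)$.

Let $R$ be the ring of polynomials over $\ZZ$ in the points of $C$, with their differences inverted. The data of type $\tau$ on a fixed space $\bigoplus H_c$ form an $R$-scheme $X$ of finite type. Semistability defines an open subscheme $X^{ss}$, since Grassmannians are proper. Over a finite field it is unchanged by field extension, by uniqueness of the Harder--Narasimhan filtration.

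If $P_\tau=0$, then $X^{ss}$ has no point over a finite field, so it is empty. If $P_\tau\ne0$, the image of $X^{ss}$ in $\operatorname{Spec}R$ is constructible and contains all closed points, so it is everything. This proves (1).

In case (2), semistable data of type $\tau$ are stable, so the variations are irreducible. Work over $\CC$. The triples $(B,N,A)$ with $NB^x\subset B^{x+1}$ form a smooth variety, projective over a product of nilpotent cones. In it, $X$ is the zero scheme of the section $U\bmod\mathfrak h$ of a vector bundle. By Lemma \ref{lem:ext} with $S=Q$, this section is transverse along $X^{ss}$.

Keeping $X$ fixed, approximate the jumps by rational numbers of total degree zero, without changing the sign of the degree of any subtype. They define a linearization for the group $\prod\GL(H_c)$. The Hilbert--Mumford weights are the slopes computed in the proof of Proposition \ref{prop:KN}, so the stable and semistable loci both equal $X^{ss}$. The group acts freely modulo scalars, and invariant functions on the nilpotent cones are constant. So the quotient is smooth and projective, of dimension $1-\chi(\tau,\tau)$.

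By Lang's theorem, a good reduction of this quotient has $(q-1)P_\tau(q)$ points over every finite extension $\FF_q$ of its base field. The Weil conjectures give the assertion on Betti numbers.
\end{proof}

\appendix
\section{Convolution and Brieskorn lattices}\label{app}

Formula \eqref{eq:TS} is a known form of the Thom--Sebastiani theorem (see \cite[Prop.~3.37]{Sab18}, in the arXiv numbering). We include a proof in our normalization.

For a Hodge module $M$, let $R_FM=\bigoplus_kF_kMz^k$ be its Rees module. The operator $z\partial_t-1$ is injective on $R_FM$, and its cokernel is $\varinjlim(F_kM,\partial_t)=G_0(M)$. This cokernel is zero if $M$ is constant.

Embed $\Af^2$, with coordinates $t,t'$, in $Y=\Af^1_s\times\PP^1_t$ by $s=t+t'$. Let $\mathcal N$ be the minimal extension to $Y$ of the Hodge module $M\boxtimes M'$. By Saito's direct image theorem \cite{Sai88,SS}, the direct image to $\Af^1_s$ of the relative de Rham complex of $R_F\mathcal N$, with differential $z\nabla$, has for cohomology the Rees modules of polarizable Hodge modules $M^{(j)}$, $j=-1,0,1$. By definition, $M*M'$ is the non-constant part of $M^{(0)}$.

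Consider the complex $(\Omega_Y^\bullet\otimes R_F\mathcal N,\ z\nabla-ds\wedge)$. Its hypercohomology on $Y$ consists of the free $\CC[z]$-modules $G_0(M^{(j)})$. On $\Af^2$, its complex of sections is the Koszul complex of $z\partial_t-1$ and $z\partial_{t'}-1$ on $R_FM\otimes_{\CC[z]}R_FM'$. The only cohomology of the latter is $G_0(M)\otimes G_0(M')$. Restriction to $\Af^2$ therefore gives a functorial horizontal map
\[
\rho:G_0(M*M')\to G_0(M)\otimes_{\CC[z]}G_0(M').
\]

Modulo $z$, our complex is the Koszul complex of $\gr^F\mathcal N$ along the section $ds$ of $T^*Y$. Let $C$ and $C'$ be the singular sets of $M$ and $M'$. The characteristic variety of $\mathcal N$ lies in the union of the conormal bundles to the strata defined by the normal crossing divisor $\{t\in C\}\cup\{t'\in C'\}\cup\{t=\infty\}$. The section $ds$ meets this union only above $C\times C'\subset\Af^2$. So restriction to $\Af^2$ does not change the hypercohomology modulo $z$, and $\rho$ is an isomorphism at $z=0$.

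The determinant of $\rho$ is horizontal and nonzero, and the connections have no pole on $\CC^*$. So this determinant vanishes nowhere, and $\rho$ is an isomorphism.\qed

\end{document}
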